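\documentclass[parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\d}{\mathrm d}
\newcommand{\mf}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}

\title{Einstein metrics on Dehn fillings of quaternionic and octonionic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Einstein Dehn filling from real hyperbolic manifolds to quaternionic and octonionic hyperbolic manifolds. Given such a manifold of finite volume with nilmanifold cusps, we collapse a central circle in each cusp. We prove that the resulting closed manifold carries an Einstein metric of negative scalar curvature, provided that finitely many circles per cusp are avoided. The cusps are closed by a new Einstein metric of cohomogeneity one. It is obtained by a twist, and the Heisenberg group of the cusp acts on it as a central extension of the symmetry group of the untwisted manifold. As an application, we find in every dimension $4n\geq 8$ infinitely many homotopy types of closed Einstein manifolds with uniformly bounded volume and curvature, generic holonomy, and infinite fundamental group with property (T).
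\end{abstract}

\tableofcontents

\section{Introduction}

Thurston discovered in the 1970s that the cusps of a hyperbolic three-manifold can be closed in infinitely many ways without losing the hyperbolic structure. In higher dimensions this fails, but Anderson \cite{And} and Bamler \cite{Bam1} showed that it remains true for Einstein metrics: all sufficiently long Dehn fillings of a real hyperbolic manifold with toral cusps are Einstein. This is one of the main sources of closed Einstein manifolds of negative scalar curvature, next to locally symmetric spaces, K\"ahler--Einstein manifolds and the branched covers of \cite{FP,HJ}.

Dehn filling makes sense for every locally symmetric space of rank one. After passing to a finite cover, each cusp cross-section is a nilmanifold, and one collapses a circle in its central torus. For complex hyperbolic manifolds there is only one such circle. Collapsing it gives the toroidal compactification, whose K\"ahler--Einstein metrics with small cone angles were studied by Biquard and Guenancia \cite{BG}. For quaternionic and octonionic hyperbolic manifolds the central torus has dimension three and seven, so there are infinitely many fillings. Whether they carry Einstein metrics has, to our knowledge, remained open. We prove that all sufficiently long ones do (Theorem~\ref{thm:main}).

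What is missing in these cases is a local model. Anderson closes the cusps with the toral black hole metric, which is given by an explicit formula, and we know of no counterpart here. A model must also be non-degenerate, and this cannot be deduced from the sign of its curvature: it contains a non-abelian nilpotent group as a totally geodesic submanifold, so its sectional curvature takes both signs. For cusp closing under the constraint of non-positive curvature, see \cite{HS}.

Our construction of the model resembles one studied by Cort\'es, Saha and Thung \cite{CST}. They consider metrics obtained by a deformation along a Killing field followed by Swann's twist \cite{Swa}. They show that the symmetries of the initial data survive, as a central extension, once they are corrected by their Hamiltonians. This is why the one-loop deformations of homogeneous $c$-map spaces have cohomogeneity at most one. Those quaternionic K\"ahler metrics have quotients with cusps \cite{CRT}, but they cannot close a cusp, because they approach the undeformed metric at the cusp end. The same is true of the Einstein deformations in \cite{Tho}. We give up the quaternionic K\"ahler condition and twist by a circle action with a fixed set of codimension two. The central extension is then the full Heisenberg group of the cusp. Consequently a single model serves for all cusps and all slopes, and both its existence and its non-degeneracy become questions about ordinary differential equations.

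Section~\ref{sec:prelims} describes the twist and collects facts about the linearized Einstein operator which go back to Biquard \cite{Biq} and Bamler \cite{Bam2}. In Section~\ref{sec:main} we construct the model by combining a convex variational problem with a fixed point argument. The a priori bounds from this construction are then used to prove non-degeneracy. The gluing follows the scheme of \cite{And,Bam1}. It is simpler than in the real case, because our cusps have no bounded infinitesimal deformations.

In Section~\ref{sec:ex} we examine the resulting closed manifolds. They have generic holonomy, represent infinitely many homotopy types, and admit no metric of non-positive curvature.

\section{Preliminaries}\label{sec:prelims}

We first fix the notation for cusps, then describe the manifold which will replace them, and finally discuss the linear theory on the symmetric space.

\subsection{Cusps and their Dehn fillings}

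Throughout, $X$ is either $\mathbb HH^n$ with $n\geq2$, or $\mathbb OH^2$. Its horospherical group $N$ has Lie algebra $\mf n=\mf v\oplus\mf z$ with center $\mf z$. We write $\dim\mf v=4\kappa$ and $\dim\mf z=m$, so that $(\kappa,m)$ is $(n-1,3)$ or $(2,7)$, and we set
\[
 l=m-1,\qquad \Lambda=\kappa+m,\qquad \nu=2\kappa+m .
\]
Let $Z_1,\dots,Z_m$ be an orthonormal basis of $\mf z$, with dual left-invariant forms $\theta_i$. The bracket is given by $\langle[v,w],Z_i\rangle=\langle J_iv,w\rangle$, where the $J_i$ are anticommuting orthogonal complex structures on $\mf v$. On $X=\R\times N$ the symmetric metric is
\[
 g_0=\d t^2+e^{t}g_{\mf v}+e^{2t}\sum_{i=1}^m\theta_i^2,\qquad \Ric_{g_0}=-\Lambda g_0 .
\]
The compact group $K_0=Sp(n-1)Sp(1)$, respectively $Spin(7)$, acts on $N$ by automorphisms preserving $g_0$. It is transitive on the unit sphere of $\mf z$. The dilations $(v,z)\mapsto(e^{-T/2}v,e^{-T}z)$, combined with $t\mapsto t+T$, also preserve $g_0$.

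Let $M=\Gamma\backslash X$ be a complete non-compact manifold of finite volume. We say that $M$ has \emph{nilmanifold cusps} if its ends are isometric to $\Gamma_k\backslash\{t\leq0\}$ for lattices $\Gamma_k\subset N$. This holds whenever $\Gamma$ is neat, and can therefore be achieved by passing to a finite cover.

\begin{mydef}
A \emph{slope} at the $k$-th cusp is a primitive element $\gamma_k$ of $\Gamma_k\cap\exp\mf z\cong\Z^m$. Its \emph{length} is $|\log\gamma_k|$. The subgroup $\exp(\R\log\gamma_k)$ fibers $\Gamma_k\backslash N$ by circles. Given a slope at each cusp, the \emph{Dehn filling} $M_\gamma$ is the closed manifold obtained by replacing each cusp by the corresponding disk bundle.
\end{mydef}

We will use the Einstein equation for metrics $\d t^2+g_t$, where $g_t$ is left-invariant on $N$. Let $V$ be the volume density and $r$ the Ricci endomorphism of $g_t$. The components of $\Ric=-\Lambda g$ tangent to $N$ read
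\begin{equation}\label{eq:tangential}
 \tfrac12\big(Vg_t^{-1}g_t'\big)'=V(r+\Lambda).
\end{equation}
If $\mf v$ and $\mf z$ are orthogonal, with Gram matrices $C_{\mf v}$ and $C_{\mf z}$, then $r$ preserves both, and
\begin{equation}\label{eq:nilricci}
 r|_{\mf v}=\tfrac12\sum_{i,j}(C_{\mf z})_{ij}\,C_{\mf v}^{-1}J_iC_{\mf v}^{-1}J_j,\qquad
 r|_{\mf z}=-\tfrac14\big(\tr(C_{\mf v}^{-1}J_iC_{\mf v}^{-1}J_j)\big)_{i,j}\;C_{\mf z}.
\end{equation}

\subsection{The twist and its symmetries}

Let $Z$ generate an isometric circle action on a Riemannian manifold $W$. Let $E\to W$ be a circle bundle with a connection whose curvature $\omega$ satisfies $\iota_Z\omega=-\d f$, with $f$ nowhere zero. The function $f$ determines a lift of $Z$ to $E$. When the quotient of $E$ by this lift is smooth, it is called the \emph{twist} of $W$ \cite{Swa}. Invariant tensors pass from $W$ to the twist through the horizontal distribution.

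Suppose that $U$ is a Killing field which preserves $Z$ and $f$, and that $\iota_U\omega=-\d f_U$. The twist of $U$ need not be Killing. The observation of \cite[Section~3.1]{CST} is that the twist of $U-(f_U/f)Z$ is Killing, and that these fields generate a central extension of the original symmetry algebra.

The same pattern appears for
\[
 W=\R^2\times N',\qquad E=\R^2\times N/\langle\exp\tau Z_1\rangle,\qquad\text{where } N'=N/\exp(\R Z_1)
\]
and $\tau>0$. The connection is given by $\theta_1$, the field $Z$ rotates $\R^2=\mathbb C$, and $f$ is constant. The Hamiltonians of the right-invariant fields of $N'$ are affine functions of the $\mf v$-coordinates, and the central extension is $\mf n$. Explicitly, the twist is
\[
 Y=(\R^2\times N)/\R,\qquad s\cdot(x,n)=\big(e^{-2\pi is/\tau}x,\;n\exp(sZ_1)\big),
\]
and the corrected symmetries act by left multiplication on $N$. We put $t=|x|$ and call $\{t=0\}\cong N'$ the \emph{core}. Its complement is $(0,\infty)\times N/\langle\exp\tau Z_1\rangle$.

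\begin{lem}\label{lem:twist}
Let $a/t$, $b$ and $c$ be smooth, even, positive functions of $t$, with $a'(0)=2\pi/\tau$. Then
\begin{equation}\label{eq:ansatz}
 g=\d t^2+a^2\theta_1^2+b^2g_{\mf v}+c^2\sum_{i=2}^m\theta_i^2
\end{equation}
extends to a smooth, complete, $N$-invariant metric on $Y$. The left-invariant vector fields of $N$ extend smoothly to $Y$. If $\Pi\subset N$ is a lattice in which $\exp\tau Z_1$ is primitive, then $\Pi/\langle\exp\tau Z_1\rangle$ acts freely and properly on $Y$, and the quotient is the plane bundle associated with the circle fibration of $\Pi\backslash N$.
\end{lem}

\begin{proof}
Write $x=te^{2\pi is/\tau}$. The metric $\d t^2+a^2\d s^2+b^2g_{\mf v}+c^2\sum_{i\geq2}\theta_i^2$ is smooth on $W$, and its twist is \eqref{eq:ansatz}. The group $N$ acts on $E$ preserving the connection and covering isometries of $W$, so it acts isometrically on $Y$. It is cocompact on each set $\{t\leq T\}$, which gives completeness. Left-invariant fields descend from $\R^2\times N$ because $Z_1$ is central. Finally, $\Pi/\langle\exp\tau Z_1\rangle$ is a lattice in $N'$, and $Y\to N'$ is an equivariant plane bundle.
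\end{proof}

\subsection{The linearized Einstein operator}

For a Riemannian metric $g$, let $L=\Delta_L+2\Lambda$, where $\Delta_L$ is the Lichnerowicz Laplacian on symmetric two-tensors. Let $\beta=\delta+\frac12\d\tr$ be the Bianchi operator. We use the following standard identities \cite{Bes,Biq}. The linearization of $g\mapsto\Ric_g+\Lambda g$ is $\frac12L-\delta^*\beta$, and
\begin{equation}\label{eq:bianchi}
 2\beta\delta^*=\nabla^*\nabla-\Ric .
\end{equation}
If $\Ric=-\Lambda g$, then $\beta L=(\nabla^*\nabla+\Lambda)\beta$.

The next three statements belong to the linear theory developed in \cite{Biq,Bam2}. We include proofs of the versions we need.

\begin{lem}\label{lem:indicial}
On $N$-invariant tensors on $X$, written in the orthonormal frame adapted to $\R\partial_t\oplus\m f v\oplus\mf z$, we have $L=-\partial_t^2-\nu\partial_t+B$ for a constant, positive-definite symmetric matrix $B$.
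\end{lem}

\begin{proof}
On a symmetric space, $-\Delta_L$ is the Casimir operator of the isometry group. Its radial part on $N$-invariant sections is $\partial_t^2+\nu\partial_t+C$, where $C\geq0$ is the Casimir operator of $K_0$ on $\Sym^2(\R\oplus\mf v\oplus\mf z)$. Thus $B=2\Lambda-C$.

In our normalization, $C$ acts on $\mf z$ by $m-1$ and on $\mf v$ by $\kappa+\frac m2-\frac14$. The highest weights satisfy $|\lambda_{\mf z}|^2=1$, $|\lambda_{\mf v}|^2=\frac34$ and $\langle\lambda_{\mf v},\lambda_{\mf z}\rangle=\frac12$. On a tensor product, the largest eigenvalue of $C$ is $C(\lambda+\mu)=C(\lambda)+C(\mu)+2\langle\lambda,\mu\rangle$. For $\Sym^2\mf z$, $\mf v\otimes\mf z$ and $\Sym^2\mf v$ this gives
\[
 2m,\qquad \kappa+\tfrac{3m}2-\tfrac14,\qquad 2\kappa+m+1 .
\]
These numbers, and the eigenvalues on the remaining summands $\R$, $\mf v$ and $\mf z$, are smaller than $2\Lambda=2\kappa+2m$, since $m>1$.
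\end{proof}

\begin{lem}\label{lem:decay}
Let $f$ be a bounded vector-valued solution of $f''+Hf'=B(t)f$ on a half-line. Assume that $H\geq\nu$ is bounded and that $B(t)\to B$. Then $f,f'=O(e^{-\nu t})$.
\end{lem}

\begin{proof}
There are $\epsilon>0$ and $t_0$ such that $|f|''+H|f|'\geq\epsilon|f|$ wherever $t\geq t_0$ and $f\neq0$. Choose $C>0$ so that $y=|f|-Ce^{-\nu t}$ is negative at $t_0$. Since $H\geq\nu$, we have $y''+Hy'\geq\epsilon y$ wherever $y>0$. As $y$ is bounded, the maximum principle gives $y\leq0$. The bound on $f'$ follows from the equation.
\end{proof}

\begin{prop}\label{prop:liouville}
Every bounded solution of $Lh=0$ on $X$ vanishes.
\end{prop}

\begin{proof}
Suppose that $h(o)\neq0$, and let $K$ be the isotropy group of $o$. Project $h$ onto the finitely many $K$-types occurring in $\Sym^2T_o^*X$. This preserves the equation, boundedness and the value at $o$.

In polar coordinates, using radial parallel transport, $h$ is now a function of the radius $t$ with values in a finite-dimensional space. It solves $h''+Hh'=B(t)h$ with $H=2\kappa\coth\frac t2+m\coth t$. Each covariant derivative along the distance spheres is the sum of a derivative along $K$, with coefficient $1/\sinh\alpha t$, and an algebraic term, with coefficient $\coth\alpha t$, where $\alpha\in\{\frac12,1\}$. As $t\to\infty$ these converge to the covariant derivatives of invariant tensors along a horosphere. Hence $B(t)\to B$.

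By Lemma~\ref{lem:decay}, $|h|=O(e^{-\nu t})$, so $h\in L^2$. But $L$ has no $L^2$-kernel on a negatively curved symmetric space, by Koiso's Weitzenb\"ock formula (see \cite[12.67]{Bes} and \cite{Biq}).
\end{proof}

\section{Einstein metrics on the twist and on Dehn fillings}\label{sec:main}

We now find an Einstein metric of the form \eqref{eq:ansatz} which is asymptotic to $g_0$. We then prove the analog of Proposition~\ref{prop:liouville} for it, and use it to close the cusps.

\subsection{The model metric}

For a metric \eqref{eq:ansatz}, the density $V$ is a constant multiple of $ac^lb^{4\kappa}$. We introduce
\[
 H=\frac{V'}V,\qquad Df=f''+Hf',\qquad P=e^p=\frac{a^2}{b^4},\qquad Q=e^q=\frac{c^2}{b^4},\qquad S=P+lQ .
\]
By \eqref{eq:nilricci}, equation \eqref{eq:tangential} becomes
\begin{equation}\label{eq:abc}
 D\log a=\Lambda+\kappa P,\qquad D\log c=\Lambda+\kappa Q,\qquad D\log b=\Lambda-\tfrac12S .
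\end{equation}
Taking linear combinations, we obtain a closed system for $(p,q,V)$:
\begin{gather}
 Dp=2\kappa(P-1)+2(S-m),\qquad Dq=2\kappa(Q-1)+2(S-m),\label{eq:pq}\\
 V''=\big(\nu^2+\kappa(m-S)\big)V.\label{eq:V}
\end{gather}
The symmetric metric corresponds to $p=q=0$.

For fixed $V$, the system \eqref{eq:pq} is variational. To see this, we equip $\R^2$ with the inner product $(\cdot,\cdot)$ whose quadratic form is
\begin{equation}\label{eq:norm}
 |\psi|^2=\psi_1^2+l\psi_2^2-\frac{(\psi_1+l\psi_2)^2}{\Lambda}
 =\frac lm(\psi_1-\psi_2)^2+\Big(\frac1m-\frac1\Lambda\Big)(\psi_1+l\psi_2)^2 .
\end{equation}
It has the following property: if $x_i=2\kappa y_i+2(y_1+ly_2)$ for $i=1,2$, then
\begin{equation}\label{eq:gradient}
 (x,\psi)=2\kappa(y_1\psi_1+ly_2\psi_2).
\end{equation}

The following observation will be used several times.

\begin{lem}\label{lem:monotone}
Let $\varrho$ be continuous on $[0,\infty)$ and positive on $(0,\infty)$, with $\varrho(0)=0$. Let $f$ be a $C^1$ map from $[0,\infty)$ to a Euclidean space which tends to $0$ at infinity. If $\langle(\varrho f')',f\rangle\geq0$ on $(0,\infty)$, then $f=0$.
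\end{lem}

\begin{proof}
The function $\varrho\langle f',f\rangle$ vanishes at $0$ and is non-decreasing. Hence $|f|$ is non-decreasing.
\end{proof}

\begin{prop}\label{prop:ode}
The system \eqref{eq:pq}--\eqref{eq:V} has a solution on $(0,\infty)$ with the following properties. The functions $V/t$, $p-2\log t$ and $q$ are smooth and even, and $V'(0)=1$. Moreover $P\leq1\leq Q$ and $S\leq m$, and $p,q\to0$ at infinity.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the set of continuous functions $\sigma:[0,\infty)\to[0,1]$, with the topology of locally uniform convergence. We will find $m-S$ as a fixed point in $\mathcal C$.

\emph{Step 1: the weight.} Given $\sigma\in\mathcal C$, define $V$ by
\[
 V''=(\nu^2+\kappa\sigma)V,\qquad V(0)=0,\qquad V'(0)=1 .
\]
Then $V'^2-\nu^2V^2$ is non-decreasing. Therefore
\begin{equation}\label{eq:Vbounds}
 V'\geq1,\qquad H\geq\nu,\qquad \nu V\geq\sinh\nu t,\qquad
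 G(t):=2\int_t^\infty\frac{\d s}{V(s)}\leq\frac2{\nu V(t)} .
\end{equation}
Note that $DG=0$ and that $G=-2\log t+O(1)$ near $0$.

Let $\mathcal H$ be the Hilbert space of maps $\psi:(0,\infty)\to\R^2$ which tend to $0$ at infinity and have $\|\psi'\|^2=\int_0^\infty V|\psi'|^2<\infty$. The Cauchy--Schwarz inequality and \eqref{eq:Vbounds} give
\begin{equation}\label{eq:sobolev}
 |\psi|\leq\sqrt{G/2}\;\|\psi'\|\leq\frac{\|\psi'\|}{\sqrt{\sinh\nu t}},\qquad
 \int_0^\infty|\psi|\,\d t\leq\frac4\nu\|\psi'\| .
\end{equation}
For the last inequality, substitute $v=\sinh\nu t$ and use $\int_0^\infty(v+v^3)^{-1/2}\d v\leq 2+2$.

\emph{Step 2: solving \eqref{eq:pq}.} On $\mathcal H$ consider the functional
\[
 \mathcal F(\psi)=\int_0^\infty V\Big(\frac{|\psi'|^2}{4\kappa}+e^{-G}(e^{\psi_1}-1-\psi_1)+l(e^{\psi_2}-1-\psi_2)-(1-e^{-G})\psi_1\Big)\d t .
\]
Since $V(1-e^{-G})\leq2/\nu$, the last term is a bounded linear functional by \eqref{eq:sobolev}. The two middle terms are convex and non-negative. Thus $\mathcal F$ is convex, lower semicontinuous and coercive, and it has a minimizer $\psi$. From $\mathcal F(\psi)\leq\mathcal F(0)=0$ we get a bound on $\|\psi'\|$ which does not depend on $\sigma$.

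Set $p=\psi_1-G$ and $q=\psi_2$. By \eqref{eq:gradient}, the Euler--Lagrange equations are \eqref{eq:pq}, with the natural boundary condition $V\psi'\to0$ at $0$. Near $0$ we have $|\psi|=O(|\log t|^{1/2})$ by \eqref{eq:sobolev}, so the right-hand sides of \eqref{eq:pq} are $O(t^{-1/2})$. Integrating the equations shows that $\psi$ is bounded in $C^1$ on each interval $[0,T]$, uniformly in $\sigma$.

The function $\psi$ is the only $C^1$ solution on $[0,\infty)$ which tends to $0$ at infinity. Indeed, by \eqref{eq:gradient} and the monotonicity of the exponential function, Lemma~\ref{lem:monotone} applies to the difference of two such solutions.

\emph{Step 3: a priori bounds.} Since $P^2+lQ^2\geq S^2/m$, we have
\[
 DS\geq P\,Dp+lQ\,Dq=2\kappa(P^2+lQ^2-S)+2S(S-m)\geq2\Big(\frac\kappa m+1\Big)S(S-m).
\]
Moreover $VS'\to0$ at $0$ and $S\to m$ at infinity. The maximum principle gives $S\leq m$. It follows that $Dq\leq2\kappa(e^q-1)$, so $q$ has no negative minimum, and $Q\geq1$. Hence $P\leq m-l=1$ and $0\leq m-S\leq1$.

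\emph{Step 4: the fixed point.} We have defined a map $\mathcal C\to\mathcal C$, $\sigma\mapsto m-S$. Its image is locally equicontinuous, hence relatively compact. It is also continuous. Indeed, if $\sigma_j\to\sigma$, then the bounds of Step 2 and \eqref{eq:sobolev} show that every subsequence of $(\psi_j)$ subconverges to a decaying $C^1$ solution for $\sigma$, and this solution is unique. The Schauder--Tychonoff theorem now provides a fixed point, which solves \eqref{eq:pq} and \eqref{eq:V}.

It remains to check smoothness at $0$. The function $V/t$ solves a radial Poisson equation on $\R^3$. The operator $D$ is the radial Laplacian of $\R^2$ plus the drift $(\log(V/t))'\partial_t$. Finally, $G'+2/t=2/t-2/V$. Elliptic bootstrapping shows that $V/t$, $\psi$ and $G+2\log t$ are smooth and even.
\end{proof}

We fix such a solution and write $\varphi=(p,q)$.

\begin{lem}\label{lem:speed}
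We have $|\varphi'|\leq2/V$.
\end{lem}

\begin{proof}
Let $y$ be either $p-q$ or $p+lq$. Then $Dy$ is $2\kappa(P-Q)$ or $2\Lambda(S-m)$, so $Dy\leq0$. Furthermore $y\leq0$, because $P\leq Q$ and $p+lq\leq S-m$. The function $Vy'$ is non-increasing and starts at $2$. It never becomes negative, since $y\leq0$ and $y\to0$ at infinity. Thus $0\leq y'\leq2/V$. The claim follows from \eqref{eq:norm}, where the two coefficients add up to less than $1$.
\end{proof}

\begin{thm}\label{thm:model}
For some $\tau>0$, the twist $Y$ carries a complete $N$-invariant metric $g_Y$ of the form \eqref{eq:ansatz} with $\Ric=-\Lambda g_Y$. As $t\to\infty$, the difference $g_Y-g_0$ and all its covariant derivatives decay exponentially with respect to $g_0$.
\end{thm}

\begin{proof}
Let $b$ solve the last equation of \eqref{eq:abc} with $b'(0)=0$. This determines $b$ up to a positive factor. Put $a=b^2e^{p/2}$, $c=b^2e^{q/2}$ and $\tau=2\pi/a'(0)$. The other two equations of \eqref{eq:abc} then follow from \eqref{eq:pq}, and Lemma~\ref{lem:twist} gives a smooth metric $g_Y$.

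By \eqref{eq:abc} and \eqref{eq:V}, the functions $V(\log ac^lb^{4\kappa})'$ and $V'$ have the same derivative. Both tend to $1$ at $0$. Hence $V$ is proportional to the volume density, and \eqref{eq:tangential} holds.

The mixed components $\Ric(\partial_t,e)$, $e\in\mf n$, vanish because $g_t^{-1}g_t'$ is diagonal and $\operatorname{ad}e$ is strictly triangular. Therefore $\Ric+\Lambda g_Y=u\,\d t^2$ for a function $u(t)$. The contracted Bianchi identity says that $V^2u$ is constant. Since $u$ is bounded near the core, $u=0$.

By Lemma~\ref{lem:speed}, $\varphi$ decays exponentially. From
\[
 (H-\nu)'+(H+\nu)(H-\nu)=\kappa(m-S)
\]
we see that $H\to\nu$ exponentially. Then \eqref{eq:abc} gives $b'/b\to(\Lambda-\frac m2)/\nu=\frac12$ exponentially. We choose the free factor in $b$ so that $e^{-t/2}b\to1$. Then $e^{-t}a$ and $e^{-t}c$ also tend to $1$ exponentially. Higher derivatives are controlled by the equations.
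\end{proof}

In particular, $V$ is comparable to $e^{\nu t}$ for large $t$. Hence $\varphi$, $\varphi'$ and $\varphi''$ are $O(e^{-\nu t})$.

\subsection{Non-degeneracy}

We begin with the variations that stay within the ansatz \eqref{eq:ansatz}. The linearization of \eqref{eq:pq} has a favorable sign for fixed $V$, and the issue is to control the variation of $V$. A dot denotes a first-order variation.

\begin{lem}\label{lem:diagonal}
Let $\psi=(\dot p,\dot q)$ and $\dot H$ be smooth on $[0,\infty)$ and solve the linearization of \eqref{eq:pq}--\eqref{eq:V}. If $\psi,\psi'=O(e^{-\nu t})$, then $\psi=0$ and $\dot H=0$.
\end{lem}

\begin{proof}
Put $\dot S=P\psi_1+lQ\psi_2$. Since $V''/V=H'+H^2$, the linearized equations are
\[
 D\psi_1+\dot Hp'=2\kappa P\psi_1+2\dot S,\qquad
 D\psi_2+\dot Hq'=2\kappa Q\psi_2+2\dot S,\qquad
 (V^2\dot H)'=-\kappa V^2\dot S .
\]
Let $I^2=\int_0^\infty V(P\psi_1^2+lQ\psi_2^2)$. We pair the first two equations with $V\psi$ and integrate by parts. The boundary terms vanish, and \eqref{eq:gradient} yields
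\begin{equation}\label{eq:energy}
 \|\psi'\|^2+2\kappa I^2=\int_0^\infty V\dot H\,(\varphi',\psi)\,\d t .
\end{equation}

As $S\leq m$, we have $\dot S^2\leq m(P\psi_1^2+lQ\psi_2^2)$. As $V'\geq1$, we have $\int_0^tV^3\leq V(t)^4/4$. The third equation therefore gives
\[
 |\dot H(t)|\leq\frac\kappa{V(t)^2}\Big(\int_0^tV^3\Big)^{1/2}\Big(\int_0^tV\dot S^2\Big)^{1/2}\leq\frac{\kappa\sqrt m}2\,I .
\]
By Lemma~\ref{lem:speed} and \eqref{eq:sobolev}, $\int_0^\infty V|\varphi'||\psi|\leq\frac8\nu\|\psi'\|$. Finally, $\nu^2=(2\kappa+m)^2\geq8\kappa m$. The right-hand side of \eqref{eq:energy} is thus at most
\[
 \frac{4\kappa\sqrt m}\nu\,I\,\|\psi'\|\leq\sqrt{2\kappa}\,I\,\|\psi'\|\leq\tfrac12\big(\|\psi'\|^2+2\kappa I^2\big).
\]
Hence $\psi=0$, and then $\dot H=0$.
\end{proof}

\begin{prop}\label{prop:nondeg}
Every bounded $N$-invariant solution of $Lh=0$ on $(Y,g_Y)$ vanishes.
\end{prop}

\begin{proof}
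The curvature of $g_Y$ has bounded derivatives of all orders, so the same holds for $h$ by elliptic estimates. By the Omori--Yau maximum principle, $\nabla^*\nabla+\Lambda$ has no bounded kernel. Hence $\beta h=0$, and $h$ solves the linearized Einstein equation.

In the adapted orthonormal frame, $h''+Hh'=B(t)h$, and $B(t)\to B$ by Theorem~\ref{thm:model}. Lemmas~\ref{lem:indicial} and \ref{lem:decay} show that $h,h'=O(e^{-\nu t})$ in this frame.

\emph{Step 1: change of gauge.} Extend $Z_1,\dots,Z_m$ to an orthonormal basis $(e_j)$ of $\mf n$. The fields $e_j$ and $t\partial_t$ are smooth and invariant on $Y$, so evaluating $h$ on them gives smooth even functions of $t$. Along the core, $h$ is invariant under rotations of the normal plane. It is therefore a multiple of $g_Y$ on that plane, and it has no components mixing that plane with the core. Consequently
\[
 \xi(t)=\frac12\int_0^th(\partial_t,\partial_t),\qquad
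 y_j(t)=-\int_t^\infty\frac{h(\partial_t,e_j)}{g_Y(e_j,e_j)}
\]
are smooth, with $\xi$ odd and the $y_j$ even. The field $U=\xi\partial_t+\sum y_je_j$ is smooth, invariant and bounded on $Y$.

The tensor $\tilde h=h-\mathcal L_Ug_Y$ satisfies $\tilde h(\partial_t,\cdot)=0$. It is thus a variation of $g_t$ solving the linearization of \eqref{eq:tangential}. Decompose it as
\[
 \tilde h=\tilde h_0+b^2u_1+c^2u_2+2a^2\,\theta_1\cdot\alpha_0+2a^2\,\theta_1\cdot\alpha_1+2c^2\sum_{i\geq2}\theta_i\cdot\alpha_i .
\]
Here $\tilde h_0$ is a variation of $a,b,c$. With $\mf z'=\mf z\cap Z_1^\perp$, the tensors $u_1$ and $u_2$ are trace-free symmetric forms on $\mf v$ and $\mf z'$. Further, $\alpha_0\in\mf z'^*$ and $\alpha_1,\dots,\alpha_m\in\mf v^*$.

The $u_i$ and $\alpha_i$ are smooth up to $t=0$, because $\tilde h(Z_1,e_j)$ is even and vanishes at $0$. They tend to $0$ at infinity, because $\xi\partial_t$ contributes only to $\tilde h_0$ and the rest of $U$ decays.

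\emph{Step 2: the components transverse to the ansatz.} We linearize \eqref{eq:tangential}. The forms $\alpha_i$ with $i\geq1$ describe the pullback of $g_t$ by an automorphism $1+A$ of $\mf n$, with $A:\mf v\to\mf z$. They change $r$ only by the map $[r,A]:\mf v\to\mf z$. The effect of the other components on $r$ is read off from \eqref{eq:nilricci}, and the relations $J_iJ_j+J_jJ_i=-2\delta_{ij}$ show that they decouple. With $P_1=P$ and $P_i=Q$ for $i\geq2$, we obtain
\begin{gather*}
 Du_1=\sum_{i=1}^mP_i\big(u_1+J_iu_1J_i^{-1}\big),\qquad Du_2=2\kappa Qu_2,\\
 \Big(\frac{Va^2}{c^2}\alpha_0'\Big)'=2\kappa VP\alpha_0,\qquad
 \Big(\frac{Va^2}{b^2}\alpha_1'\Big)'=0,\qquad
 \Big(\frac{Vc^2}{b^2}\alpha_i'\Big)'=0\quad(i\geq2).
\end{gather*}
The second line consists of the blocks $\R Z_1\to\mf z'$ and $\mf z\to\mf v$ of the linearized equation. Conjugation by $J_i$ is orthogonal, so Lemma~\ref{lem:monotone} applies to every one of these equations. Thus $\tilde h=\tilde h_0$.

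\emph{Step 3: the remaining component.} The functions $\dot a/a$, $\dot b/b$ and $\dot c/c$ describing $\tilde h_0$ are smooth and even. The contribution of $U$ to $(\dot p,\dot q)$ is $-\xi\varphi'$. Hence $(\dot p,\dot q)$ and its derivative are $O(e^{-\nu t})$, and Lemma~\ref{lem:diagonal} gives $\dot p=\dot q=\dot H=0$.

Now \eqref{eq:abc} yields $D(\dot b/b)=0$. So $\dot b/b$ is constant, and $\dot a/a=\dot c/c=2\dot b/b$. Along the core, $\tilde h$ is a multiple of $g_Y$ on the normal plane, and $\tilde h(\partial_t,\partial_t)=0$. This forces $\dot a/a$ to vanish at $t=0$. Therefore $\tilde h=0$.

We have shown that $h=\mathcal L_Ug_Y$. By \eqref{eq:bianchi}, the equation $\beta h=0$ means $(\nabla^*\nabla+\Lambda)U=0$. Since $U$ is bounded, $U=0$.
\end{proof}

\subsection{Application to Dehn filling}

Let $M$ have nilmanifold cusps, and choose slopes $\gamma_k$ of length at least $R$, with $R$ large. Put $T_k=\log(|\log\gamma_k|/\tau)$. After applying an element of $K_0$ and the dilation with parameter $T_k$, the $k$-th cusp becomes
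\[
 \Pi_k\backslash\{t\leq T_k\},\qquad\text{with }\gamma_k=\exp\tau Z_1 .
\]
The lattice $\Pi_k$ is obtained by contracting and rotating the fixed lattice $\Gamma_k$. It therefore has fundamental domains which shrink to the identity of $N$ as $R\to\infty$.

By Lemma~\ref{lem:twist}, we obtain $M_\gamma$ by replacing each cusp by the region $\{t\leq T_k\}$ of $\Pi_k\backslash Y$. Let $\bar g$ be the metric on $M_\gamma$ which equals $g_Y$ for $t\leq T_k-2$, equals the symmetric metric outside the sets $\{t\leq T_k-1\}$, and interpolates between the two by a fixed cutoff function of $t-T_k$.

By Theorem~\ref{thm:model}, the curvature of $\bar g$ and its derivatives are bounded uniformly in $\gamma$. Moreover, $\Ric_{\bar g}+\Lambda\bar g\to0$ uniformly with all derivatives as $R\to\infty$. We compute H\"older norms after pulling back, by the exponential map, to balls of a fixed small radius. The Schauder estimates are then uniform in $\gamma$.

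\begin{lem}\label{lem:inverse}
There are $R_0$ and $C$ such that, for $R\geq R_0$, the operator $L$ of $(M_\gamma,\bar g)$ is invertible and satisfies $\|h\|_{C^{2,\alpha}}\leq C\|Lh\|_{C^{0,\alpha}}$.
\end{lem}

\begin{proof}
Since $L$ is elliptic and self-adjoint, it suffices to prove the estimate. Suppose that it fails. By the Schauder estimates, there is a sequence of fillings with $R\to\infty$, with tensors $h_j$ and points $x_j$ such that
\[
 \sup|h_j|=|h_j(x_j)|=1,\qquad\|Lh_j\|_{C^{0,\alpha}}\to0 .
\]
The $h_j$ are uniformly bounded in $C^{2,\alpha}$. After passing to a subsequence, one of two cases occurs.

Assume first that the distance from $x_j$ to the cores tends to infinity. Identify the complement of the cores with a subset of $M$, lift to $X$, and move a lift of $x_j$ to a base point by an isometry. On balls whose radii tend to infinity sufficiently slowly, the lifted metrics converge smoothly to $g_0$. A subsequence of the $h_j$ converges to a non-zero bounded solution of $Lh=0$ on $X$. This contradicts Proposition~\ref{prop:liouville}.

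Assume next that $x_j$ stays at bounded distance from the $k$-th core, and lift to $Y$. Since the fundamental domains of $\Pi_k$ shrink, the lifts of $x_j$ can be chosen in a fixed compact set. A subsequence of the $h_j$ converges to a non-zero bounded solution of $Lh=0$ on $Y$. Every element of $N$ is a limit of elements of the lattices $\Pi_k$, and these preserve the $h_j$. So $h$ is $N$-invariant, which contradicts Proposition~\ref{prop:nondeg}.
\end{proof}

\begin{thm}\label{thm:main}
Let $M$ be a complete non-compact manifold of finite volume with nilmanifold cusps, modeled on $\mathbb HH^n$, $n\geq2$, or on $\mathbb OH^2$. After excluding finitely many slopes at each cusp, every Dehn filling $M_\gamma$ carries a metric $g_\gamma$ with $\Ric=-\Lambda g_\gamma$.

These metrics have uniformly bounded curvature. As the lengths of all slopes tend to infinity, $g_\gamma$ converges smoothly on compact subsets of $M$ to the locally symmetric metric, and $\vol(M_\gamma,g_\gamma)\to\vol(M)$.
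\end{thm}

\begin{proof}
Each cusp has only finitely many slopes of length less than $R$, so we may assume that $R$ is large. Consider
\[
 \Phi(g)=\Ric_g+\Lambda g+\delta_g^*\beta_{\bar g}g .
\]
We have $\Phi(\bar g+h)=\Phi(\bar g)+\frac12Lh+\mathcal R(h)$. For small $h_1,h_2$, the remainder satisfies
\[
 \|\mathcal R(h_1)-\mathcal R(h_2)\|_{C^{0,\alpha}}\leq C\big(\|h_1\|_{C^{2,\alpha}}+\|h_2\|_{C^{2,\alpha}}\big)\|h_1-h_2\|_{C^{2,\alpha}},
\]
with $C$ independent of $\gamma$. Since $\Phi(\bar g)\to0$, Lemma~\ref{lem:inverse} and the contraction principle give a solution $g_\gamma=\bar g+h$ of $\Phi=0$, with $\|h\|_{C^{2,\alpha}}\to0$. By elliptic regularity, $h$ is smooth and tends to $0$ with all derivatives.

In particular, $g_\gamma$ has negative Ricci curvature. Let $\zeta=\beta_{\bar g}g_\gamma$. Applying $\beta_{g_\gamma}$ to $\Phi(g_\gamma)=0$ and using \eqref{eq:bianchi}, we get $(\nabla^*\nabla-\Ric)\zeta=0$. As $M_\gamma$ is closed, $\zeta=0$. Hence $g_\gamma$ is Einstein.

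The curvature bound and the convergence hold for $\bar g$, and therefore for $g_\gamma$. Finally, the ratio of the volumes of $\{t\leq T_k\}$ in $\Pi_k\backslash Y$ and in $\Pi_k\backslash X$ is
\[
 \nu e^{-\nu T_k}\int_0^{T_k}ac^lb^{4\kappa}\,\d t ,
\]
which tends to $1$ by Theorem~\ref{thm:model}.
\end{proof}

\section{Examples}\label{sec:ex}

The groups $Sp(n,1)$ and $F_{4(-20)}$ contain neat non-uniform lattices. For instance, one may take a sufficiently deep congruence subgroup of the group of matrices in $Sp(n,1)$ with entries in the Hurwitz integers. Theorem~\ref{thm:main} therefore applies in every dimension $4n\geq8$, and it gives a second family in dimension $16$. We fix $M=\Gamma\backslash X$ and describe its long fillings.

\subsection{Holonomy}

Let $d=\dim X$, and let $\mf k$ be the holonomy algebra of $X$, which is $\mf{sp}(n)\oplus\mf{sp}(1)$ or $\mf{spin}(9)$. It is a maximal subalgebra of $\mf{so}(d)$. Its weights are $\pm x_i\pm y$, respectively $\frac12(\pm x_1\pm\dots\pm x_4)$. From this one sees that $\mf k$ contains no endomorphism of rank two.

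\begin{cor}
The metric $g_Y$ has holonomy algebra $\mf{so}(d)$, and so does $g_\gamma$ if all slopes are sufficiently long. In particular, these metrics are neither K\"ahler, nor quaternionic K\"ahler, nor locally symmetric.
\end{cor}

\begin{proof}
Einstein metrics are analytic, so their holonomy algebras are spanned by the covariant derivatives of the curvature at a point. Under smooth local convergence, the holonomy algebra of the limit is therefore contained in any subsequential limit of the holonomy algebras.

Letting $t\to\infty$ in $Y$, we see that $\mf{hol}(g_Y)$ contains a conjugate of $\mf k$. At a point of the core, $\nabla Z_1$ has rank two and normalizes $\mf{hol}(g_Y)$. Since $\mf k$ is maximal and is its own normalizer, $\mf{hol}(g_Y)=\mf{so}(d)$.

Near a core, the lifts of $g_\gamma$ converge to $g_Y$. This proves the claim for $g_\gamma$. A locally symmetric metric with holonomy algebra $\mf{so}(d)$ has constant curvature, which is excluded by the convergence to $g_0$.
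\end{proof}

\subsection{Fundamental groups}

By van Kampen's theorem, $\pi_1(M_\gamma)$ is the quotient of $\Gamma$ by the normal closure of the $\gamma_k$. The lattice $\Gamma$ is hyperbolic relative to its cusp groups \cite{Far}. We use Osin's theorem \cite[Theorem~1.1]{Osi}: if normal subgroups of the peripheral subgroups avoid a certain finite set of non-trivial elements, then the quotient by their normal closure is hyperbolic relative to the quotients of the peripheral subgroups, and these inject. For long slopes this applies to $\langle\gamma_k\rangle\subset\Gamma_k$.

\begin{cor}
If all slopes are sufficiently long, then $\pi_1(M_\gamma)$ is infinite and has property (T), and $M_\gamma$ admits no metric of non-positive sectional curvature. Each isomorphism type of fundamental group occurs for only finitely many such fillings of $M$.
\end{cor}

\begin{proof}
The lattice $\Gamma$ has property (T) \cite{Kos}, and this property passes to quotients.

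Write $z=\log\gamma_k$ and $A=\Gamma_k/\langle\gamma_k\rangle$. The group $A$ is a lattice in $N/\exp(\R z)$, which is non-abelian because $m>1$. Thus $\pi_1(M_\gamma)$ contains an infinite nilpotent subgroup which is not virtually abelian. The solvable subgroup theorem then rules out a metric of non-positive curvature.

In a relatively hyperbolic group, every nilpotent subgroup which is not virtually cyclic is conjugate into a peripheral subgroup. Hence $\pi_1(M_\gamma)$ determines the groups $A$ up to isomorphism. It remains to show that $A$ determines $|z|$ up to finitely many possibilities.

Let $\mf z_k=\log(\Gamma_k\cap\exp\mf z)$. The center of $A$ is $Z(A)=\mf z_k/\Z z$. The quotient $A/Z(A)$ is a lattice in $\mf v$ which depends only on $k$. The group $\operatorname{Hom}(Z(A),\Z)$ is the intersection of the dual lattice $\mf z_k^*$ with $z^\perp$.

For $\eta$ in this group, compose $\eta$ with the commutator to obtain an integral skew form on $A/Z(A)$. Its determinant is $C_k|\eta|^{4\kappa}$, where $C_k>0$ depends only on $k$. Once $k$ is specified, the abstract group $A$ therefore determines the Euclidean lattice $\mf z_k^*\cap z^\perp$. Since $z$ is primitive, this lattice has covolume $|z|/\vol(\mf z/\mf z_k)$. This determines $|z|$.
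\end{proof}

Combining the two corollaries with Theorem~\ref{thm:main}, we obtain:

\begin{thm}
For every $n\geq2$ there are infinitely many pairwise homotopy inequivalent closed Einstein $4n$-manifolds with $\Ric=-g$ and with uniformly bounded volume and sectional curvature, which have holonomy algebra $\mf{so}(4n)$ and infinite fundamental group with property (T).\qed
\end{thm}

\begin{thebibliography}{Bam2}

\bibitem[And]{And} M.~T.~Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006), 219--261.

\bibitem[Bam1]{Bam1} R.~H.~Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. 14 (2012), 887--909.

\bibitem[Bam2]{Bam2} R.~H.~Bamler, \emph{Stability of symmetric spaces of noncompact type under Ricci flow}, Geom. Funct. Anal. 25 (2015), 342--416.

\bibitem[Bes]{Bes} A.~L.~Besse, \emph{Einstein manifolds}, Springer, 1987.

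\bibitem[Biq]{Biq} O.~Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem[BG]{BG} O.~Biquard and H.~Guenancia, \emph{Degenerating K\"ahler--Einstein cones, locally symmetric cusps, and the Tian--Yau metric}, Invent. Math. 230 (2022).

\bibitem[CRT]{CRT} V.~Cort\'es, M.~R\"oser and D.~Thung, \emph{Complete quaternionic K\"ahler manifolds with finite volume ends}, arXiv:2105.00727.

\bibitem[CST]{CST} V.~Cort\'es, A.~Saha and D.~Thung, \emph{Symmetries of quaternionic K\"ahler manifolds with $S^1$-symmetry}, Trans. London Math. Soc. 8 (2021).

\bibitem[Far]{Far} B.~Farb, \emph{Relatively hyperbolic groups}, Geom. Funct. Anal. 8 (1998), 810--840.

\bibitem[FP]{FP} J.~Fine and B.~Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020), 991--1038.

\bibitem[HJ]{HJ} U.~Hamenst\"adt and F.~J\"ackel, \emph{Negatively curved Einstein metrics on Gromov--Thurston manifolds}, preprint, 2024.

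\bibitem[HS]{HS} C.~Hummel and V.~Schroeder, \emph{Cusp closing in rank one symmetric spaces}, Invent. Math. 123 (1996), 283--307.

\bibitem[Kos]{Kos} B.~Kostant, \emph{On the existence and irreducibility of certain series of representations}, Bull. Amer. Math. Soc. 75 (1969), 627--642.

\bibitem[Osi]{Osi} D.~V.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007), 295--326.

\bibitem[Swa]{Swa} A.~Swann, \emph{Twisting Hermitian and hypercomplex geometries}, Duke Math. J. 155 (2010), 403--431.

\bibitem[Tho]{Tho} A.~Thompson, \emph{Inhomogeneous deformations of Einstein solvmanifolds}, J. London Math. Soc. 109 (2024).

\end{thebibliography}

\end{document}
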